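\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\dist}{\operatorname{dist}}
\newcommand\pt{\vskip 5pt \noindent$\bullet$ \ }

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\numberwithin{equation}{section}

\title[Sign changes of boundary values]
{Sign changes of boundary values of eigenfunctions on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^2$ be a bounded convex domain with smooth boundary of positive curvature. We prove that, in every real orthonormal basis of Dirichlet or Neumann eigenfunctions, a positive proportion of the eigenfunctions have boundary values with at least $c\lambda$ sign changes, where $\lambda^2$ is the eigenvalue. These eigenfunctions have at least $c\lambda/2$ nodal domains. For analytic boundaries the number of sign changes is $O(\lambda)$ by a theorem of Toth and Zelditch, so the order is optimal. No symmetry or genericity is assumed.

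The proof tests the boundary values against sums of Lazutkin's quasimodes, without deciding whether these are close to eigenfunctions. A theorem of Huang on rational points near surfaces shows that few quasimodes share a typical energy. Their sum then satisfies a uniform $L^4$ estimate on the boundary, because of a curvature property of the invariant circles of the billiard map which fails only for the disc.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this article we establish the lower bound
\begin{equation}\label{aim}
Z(u_j^b)\ \geq\ c\,\lambda_j \quad\text{for a set of indices $j$ of positive density}
\end{equation}
for the number $Z$ of sign changes of the boundary values $u_j^b$ of the real eigenfunctions
$$
\left\{\begin{array}{l}
-\Delta u_j=\lambda_j^2u_j\ \text{ in }\Omega,\qquad \langle u_j,u_k\rangle_{L^2(\Omega)}=\delta_{jk},\\[4pt]
Bu_j=0\ \text{ on } Y=\pa\Omega,
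\end{array}\right.
$$
of a smooth convex plane domain whose boundary has positive curvature. The sign changes are points where nodal lines reach the boundary. It follows from \eqref{aim} that the number $\nu(u_j)$ of nodal domains is at least of order $\sqrt j$ for the same indices.

Upper bounds for these quantities are well understood. Courant's theorem gives $\nu(u_j)\le j$, and Toth and Zelditch \cite{TZ} proved that $u_j^b$ has $O(\lambda_j)$ zeros on a piecewise analytic domain. Blum, Gnutzmann and Smilansky \cite{BGS} predicted that $\lambda_j$ is the true average order of the boundary count. There can be no such lower bound for every eigenfunction, as the radial eigenfunctions of the disc show. Whether $\nu(u_j)$ is at least unbounded on a general manifold is a question usually attributed to T.~Hoffmann-Ostenhof; see \cite{JZ1,JZ2}.

The published lower bounds come mainly from arithmetic or from quantum ergodicity. Ghosh, Reznikov and Sarnak \cite{GRS} obtained a power lower bound for Maass forms under the Lindel\"of hypothesis. Jung and Zelditch \cite{JZ2} combined the quantum ergodicity of boundary values \cite{GL,HZ,Bu} with a Kuznecov sum formula \cite{HHHZ} to prove that $Z(u_j^b)$ and $\nu(u_j)$ tend to infinity, along a density one sequence, on non-positively curved surfaces with concave boundary. They asked for a quantitative bound. Hezari \cite{He} extended their theorem to piecewise smooth ergodic billiards, and Zelditch \cite{Ze} obtained a logarithmic rate on negatively curved surfaces with a reflection. We know of no earlier linear lower bound for a plane domain which is not explicitly solvable.

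Smooth strictly convex billiards are never ergodic \cite{La1}, so the theorem of Hassell and Zelditch \cite{HZ} on boundary values does not apply to them. They have instead a positive density family of quasimodes \cite{KR,La2}, whose boundary values oscillate at the expected rate. But a quasimode need not be close to an eigenfunction \cite{Ar}. An eigenfunction may be a mixture of many quasimodes and of a remainder about which nothing is known. Such mixing is usually controlled by varying the operator and discarding a null set of parameters, as in \cite{GH}. Here the domain is fixed, and we show that mixing cannot remove the sign changes.

We use the following notation. The inward unit normal derivative is $\pa_n$, and $\varrho$ is a real smooth function on $Y$. The Neumann condition is the case $\varrho=0$ of the Robin condition. The finitely many eigenvalues which are not positive will be ignored.

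\medskip
\begin{center}
\begin{tabular}{|c|c|c|c|}\hline
$B$ & $Bu$ & $u_j^b$ & $k_0$\\ \hline
Dirichlet & $u|_Y$ & $\lambda_j^{-1}\pa_nu_j|_Y$ & $1/4$\\ \hline
Neumann, Robin & $(\pa_nu-\varrho u)|_Y$ & $u_j|_Y$ & $3/4$\\ \hline
\end{tabular}
\end{center}
\medskip

\noindent
The number $k_0$ is the shift in the Bohr--Sommerfeld rule of \S\ref{BS}. For a continuous real function $f$ on $Y$, we let $Z(f)$ be the largest even number of points, in cyclic order, at which $f$ is alternately positive and negative. For an arc $\Gamma\subset Y$, we let $Z_\Gamma(f)$ be the largest $k$ such that $f$ alternates at $k+1$ points of $\Gamma$. Thus $Z\ge Z_\Gamma$. Finally, $N(\lambda)=\#\{j:\lambda_j\le\lambda\}$, which is of order $\lambda^2$ by Weyl's law.

Our main result is

\begin{theo}\label{main}
Let $\Omega\subset\R^2$ be a bounded convex domain whose boundary is $C^\infty$ and has positive curvature. Impose the Dirichlet or the Neumann condition or, if $\Omega$ is not a disc, any Robin condition. Then there is $c>0$ such that, for every real orthonormal basis of eigenfunctions,
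\begin{equation}\label{main-eqn}
\liminf_{\lambda\to\infty}\ \frac1{N(\lambda)}\,\#\{j:\ \lambda_j\le\lambda,\ Z(u_j^b)\ge c\lambda_j\}\ \ge\ c.
\end{equation}
The eigenfunctions counted in \eqref{main-eqn} have more than $c\lambda_j/2$ nodal domains.

If $Y$ is real analytic, then \eqref{main-eqn} holds with $Z_\Gamma$ in place of $Z$, for any arc $\Gamma$ and with $c$ depending on $\Gamma$.
\end{theo}

Together with the upper bound of \cite{TZ}, this determines the average order of the boundary count.

\begin{cor}
If $Y$ is also real analytic, then for the Dirichlet and Neumann conditions and all large $\lambda$,
$$
c\lambda\ \le\ \frac1{N(\lambda)}\sum_{\lambda_j\le\lambda}Z(u_j^b)\ \le\ C\lambda .
$$
\end{cor}

\pt Only the dynamics near $Y$ is used. In particular, the theorem remains true if smooth holes are cut out of a noncircular $\Omega$ (\S\ref{disc}).

\pt For a fixed $c>0$, the set in \eqref{main-eqn} need not have density one; the disc is an example. We prove nothing about the eigenfunctions which avoid the invariant circles near $Y$, or about ergodic domains.

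\vskip 5pt

Let us outline the proof. As in \cite{GRS,JZ2}, we exploit the fact that a function which keeps its sign on an arc is controlled there by its integral. The integrals of $u_j^b$ over arcs are small on average:

\begin{lem}\label{periods}
For every arc $\Gamma'\subset Y$ and all large $\Lambda$,
$$
\sum_{\Lambda/2\le\lambda_j\le3\Lambda}\Big|\int_{\Gamma'}u_j^b\,ds\Big|^2\ \le\ C\Lambda|\Gamma'|,
$$
with $C$ independent of $\Gamma'$.
\end{lem}

To obtain a \emph{linear} bound from this, one has to show that $u_j^b$ is not concentrated on a set of small length. Quantum ergodicity would not give this, since it says nothing about sets which depend on $j$. The main work of the article is the following substitute.

\begin{prop}\label{test}
Suppose that $\Omega$ is not a disc. There are an arc $\Gamma\subset Y$ and constants $c,C>0$ with the following property. For every large $\Lambda$, there are at least $c\Lambda^2$ indices $j$, with $\Lambda/2\le\lambda_j\le3\Lambda$, for which $\|u_j^b\|_{L^2(Y)}\le C$ and there is a smooth function $G_j$ supported in $\Gamma$ with
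\begin{equation}\label{test-eqn}
\Big|\int_Yu_j^b\,G_j\,ds\Big|\ge c,\qquad \|G_j\|_{L^4}+\Lambda^{-1}\|G_j'\|_{L^4}\le C .
\end{equation}
If $Y$ is real analytic, $\Gamma$ may be taken inside any given arc.
\end{prop}

By H\"older's inequality, the $L^1$ norms of these boundary values are bounded below.

The function $G_j$ is a combination of boundary waves, one for each quasimode whose energy is within $O(1)$ of $\lambda_j^2$. We cannot show that the number of terms is bounded. However, Huang's theorem \cite{Hu} on rational points near surfaces shows that it is usually at most a small power of $\Lambda$. This reduces the $L^4$ estimate to excluding resonances among four waves at a time. The invariant circles form a curve in the space of functions on $Y$, and resonances are excluded where this curve is bent. We show that it is bent somewhere unless $\Omega$ is a disc. The mechanism is that of Zygmund's $L^4$ bound on the torus \cite{Zy}, and $L^4$ restriction bounds were used to count nodal intersections on the torus by Bourgain and Rudnick \cite{BR}.

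The article is organized as follows. In \S\ref{circles} we recall Lazutkin's theorem and prove the bending property, using an expansion computed in the appendix. In \S\ref{BS} we count near coincidences of quasi-eigenvalues. In \S\ref{quasi} we construct the quasimodes and express their inner products with eigenfunctions by boundary integrals. The $L^4$ estimate is in \S\ref{Lfour}. The main theorem is proved in \S\ref{Proof} for noncircular domains, and in \S\ref{disc} for the disc.

\section{Invariant circles of the billiard map}\label{circles}

Write $e(\psi)=(\cos\psi,\sin\psi)$ and $e^\perp=de/d\psi$. Parametrize $Y$ counterclockwise by arc length, $s\mapsto y(s)$, $s\in\R/L\Z$. Then $y'=e(\tau)$, and $\kappa=\tau'>0$ is the curvature. A point $(s,\theta)\in Y\times(0,\pi)$ represents the chord which leaves $y(s)$ in the direction $\tau(s)+\theta$. If it ends at $y(s_1)$, where its direction is $\tau(s_1)-\theta_1$, then the billiard map is given by $\beta(s,\theta)=(s_1,\theta_1)$, and
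\begin{equation}\label{gen}
d\,|y(s_1)-y(s)|=\cos\theta_1\,ds_1-\cos\theta\,ds .
\end{equation}
The map $\beta$ extends smoothly to $\theta=0$, where it is the identity. Put $\T=\R/2\pi\Z$.

We use Lazutkin's theorem \cite{La1,La2} in the $C^\infty$ form due to P\"oschel \cite{Poe} and Kovachev--Popov \cite{KP}; see also \cite{Po}. We take the rotation angle as the transverse coordinate.

\begin{theo}\label{KAM}
There are $\omega_0>0$, a closed set $\Theta\subset[0,\omega_0]$ with $|\Theta\cap[0,\epsilon]|>0$ for every $\epsilon>0$, and a $C^\infty$ diffeomorphism $X=(S,\vartheta)$ of $\T\times[0,\omega_0]$ onto a neighbourhood of $Y\times\{0\}$ in $Y\times[0,\pi)$, with $\vartheta(\phi,0)=0$ and $\pa_\phi S(\phi,0)>0$, such that
$$
\beta(X(\phi,\omega))=X(\phi+\omega,\omega)\qquad\text{for }\omega\in\Theta .
$$
\end{theo}

We replace $\Theta$ by the support of the restriction of Lebesgue measure to it. Then $0\in\Theta$ and $\Theta$ has no isolated points. Consequently:
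\begin{equation}\label{flat}
\begin{gathered}
\text{a smooth function which vanishes for $\omega\in\Theta$ is $O(\dist(\omega,\Theta)^\infty)$,}\\
\text{together with all its derivatives.}
\end{gathered}
\end{equation}

Write $\beta\circ X=(S_1,\vartheta_1)$. Let $\psi(\phi,\omega)=\tau(S)+\vartheta$ be the direction of the chord $X(\phi,\omega)$, and let $\ell(\phi,\omega)$ be its length. After decreasing $\omega_0$, the $\phi$-derivatives of $S$, $S_1$ and $\psi$ are positive, and the circle with parameter $\omega$ is a graph $\theta=\theta(s,\omega)<\pi/2$ with $\pa_\omega\theta>0$. We put
$$
\eta(s,\omega)=\cos\theta(s,\omega),\qquad \sigma(s,\omega)=\int_0^s\eta(t,\omega)\,dt,\qquad I(\omega)=\frac{\sigma(L,\omega)}{2\pi}.
$$
Thus $I>0$, and $\pa_\omega\eta$ and $I'$ are negative for $\omega>0$. Let $\bar\ell(\omega)$ be the mean of $\ell$ over $\phi$, and define
$$
A(\omega)=\bar\ell(\omega)-\omega I(\omega),\qquad P(\omega)=\big(I(\omega),\,A(\omega)/2\pi\big)\in\R^2 .
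$$

\begin{lem}\label{actions}
For $\omega\in\Theta\setminus\{0\}$,
\begin{equation}\label{string}
\sigma(S(\phi,\omega),\omega)+\ell(\phi,\omega)=\sigma(S(\phi+\omega,\omega),\omega)+A(\omega),
\end{equation}
and the determinants $\det(P,P')$ and $\det(P',P'')$ do not vanish.
\end{lem}

\begin{proof}
By \eqref{gen}, the two sides of \eqref{string} have the same $\phi$-derivative. They also have the same mean over $0\le\phi\le2\pi$, because $\sigma(S(\phi,\omega),\omega)-I\phi$ is periodic.

By \eqref{flat}, we may compute $\bar\ell'$ on $\Theta$ using $|y(S(\phi+\omega,\omega))-y(S(\phi,\omega))|$ in place of $\ell$. By \eqref{gen}, the terms containing $\pa_\omega S$ cancel in the mean. What remains is the mean of $\cos\vartheta\,\pa_\phi S$, which is $I$. So $A'=-\omega I'$ on $\Theta$, and by \eqref{flat} this identity may be differentiated. It gives $2\pi\det(P,P')=-I'\bar\ell$ and $2\pi\det(P',P'')=-(I')^2$.
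\end{proof}

The bending of the family of circles is measured by the Wronskian
$$
\cW=\pa_\omega\eta\;\pa_s\pa_\omega^2\eta-\pa_\omega^2\eta\;\pa_s\pa_\omega\eta .
$$

\begin{lem}\label{bend}
If $\Omega$ is not a disc, there are points $(s_*,\omega_*)\in Y\times\Theta$, with $\omega_*>0$ arbitrarily small, at which $\cW\ne0$. If $Y$ is real analytic, $s_*$ may be taken in any given open arc.
\end{lem}

\begin{proof}
Let $\Gamma_0$ be $Y$ or, in the analytic case, the given arc. Suppose that $\cW$ vanishes on $\Gamma_0\times(\Theta\cap[0,\epsilon])$. Then $\cW=O(\omega^\infty)$ for $s\in\Gamma_0$. We show that $\kappa$ is constant.

We have $\pa_\omega\eta=-\omega E(s,\omega)$ with $E$ smooth and positive, and $\cW=\omega^2E^2\,\pa_s\pa_\omega\log E$. Hence
$$
E(s,\omega)=r(s)^{-2}E_0(\omega)\,(1+O(\omega^\infty)),\qquad s\in\Gamma_0,
$$
for some smooth positive functions $r$ and $E_0$. Integrating in $\omega$, and using $1-\eta=2\sin^2(\theta/2)$, we see that $r(s)\sin(\theta(s,\omega)/2)$ is independent of $s$ up to a factor $1+O(\omega^\infty)$.

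A chord from $s$ to $s_1=s+\delta$, with $\delta>0$ small, starts on a circle whose parameter $\omega$ is comparable to $\delta$. By \eqref{flat} it ends on the same circle, up to an error $O(\omega^\infty)$. Therefore, for $s\in\Gamma_0$,
\begin{equation}\label{halfangle}
r(s)\sin\frac\theta2=r(s_1)\sin\frac{\theta_1}2\;\big(1+O(\delta^\infty)\big).
\end{equation}
By Lemma~\ref{chords} of the appendix, with everything evaluated at $s+\delta/2$,
$$
\log\frac{\sin(\theta_1/2)}{\sin(\theta/2)}=\frac{\kappa'}{3\kappa}\,\delta+\Big(\frac{\kappa'''}{120\kappa}+R_1\Big)\delta^3+O(\delta^4),
$$
where $R_1$ is a polynomial in $\kappa^{\pm1},\kappa',\kappa''$. By \eqref{halfangle}, this equals
$$
-(\log r)'\,\delta-\tfrac1{24}(\log r)'''\,\delta^3+O(\delta^4).
$$
The terms of order $\delta$ show that we may take $r=\kappa^{-1/3}$. The terms of order $\delta^3$ then give
$$
\Big(\frac1{72}-\frac1{120}\Big)\frac{\kappa'''}\kappa=R_2(\kappa^{\pm1},\kappa',\kappa'')
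$$
for another polynomial $R_2$. So $\kappa$ is real analytic on $\Gamma_0$. In both cases, then, $Y$ and $r=\kappa^{-1/3}$ are real analytic everywhere.

Fix $s\in\Gamma_0$. The direction of the chord from $s$ to $s_1$ is a branch of the argument of $(y(s_1)-y(s))/(s_1-s)$, and so is analytic in $s_1$ for $|s_1-s|<L$. The same is then true of $r(s)\sin(\theta/2)-r(s_1)\sin(\theta_1/2)$. By \eqref{halfangle} this function is flat at $s_1=s$, so it vanishes identically. Now take $s_1=s+L-\delta$ and let $\delta\downarrow0$. Both angles are $\pi-O(\delta)$, and we obtain $r(s)-r(s-\delta)=O(\delta^2)$. Thus $r'=0$ on $\Gamma_0$, and by analyticity $\kappa$ is constant.
\end{proof}

From now until the end of \S\ref{Proof}, we assume that $\Omega$ is not a disc. We fix $(s_*,\omega_*)$ as in Lemma~\ref{bend}, a closed arc $\Gamma$ around $s_*$, and a compact interval $J'\subset(0,\omega_0)$ around $\omega_*$. We take them so small that $\cW\ne0$ on $\Gamma\times J'$ and that the determinants in Lemma~\ref{actions} do not vanish on $J'$. We let $J$ be a sufficiently small compact interval around $\omega_*$, contained in the interior of $J'$.

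\section{The Bohr--Sommerfeld spectrum}\label{BS}

By Lemma~\ref{actions}, if $J'$ is small then the formula
$$
H(\lambda P(\omega))=\lambda,\qquad \lambda>0,\ \omega\in J',
$$
defines a smooth function $H$, homogeneous of degree one, on a narrow sector in the half plane $x_1>0$. Its level curves have nonzero curvature. Equivalently, for vectors $d_1,d_2\in\R^2$,
\begin{equation}\label{hess}
\nabla^2H(x)(d_1,d_2)=h(x)\,\frac{(d_1\cdot x^\perp)(d_2\cdot x^\perp)}{|x|^3},\qquad c\le|h(x)|\le C,
\end{equation}
where $x^\perp$ is $x$ rotated by a right angle. Also $\pa_2H\ne0$, because $I'\neq0$.

For large $\Lambda$, let $\cL$ be the set of points
$$
\alpha=\lambda_\alpha P(\omega_\alpha)\in\Z\times(\Z-k_0),\qquad \Lambda\le\lambda_\alpha\le2\Lambda,\quad\omega_\alpha\in J .
$$
Fix a constant $K$, to be chosen in \S\ref{quasi}. We call distinct points $\alpha,\alpha'\in\cL$ \emph{partners} if $|\lambda_\alpha-\lambda_{\alpha'}|\le K/\Lambda$. A point is \emph{good} if it has at most $\Lambda^{0.002}$ partners, and none of them is within distance $\Lambda^{0.51}$ of it.

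We need the following case of the main theorem of Huang \cite{Hu}.

\begin{theo}\label{Huang}
Let $f$ be smooth near $t^0\in\R^2$, with $\det\nabla^2f(t^0)\ne0$. There is a neighbourhood $U$ of $t^0$ such that, for all $\epsilon>0$, $Q\ge1$ and $0<\delta<1/2$,
$$
\#\big\{(q,a)\in\Z\times\Z^2:\ 1\le q\le Q,\ a/q\in U,\ \dist(qf(a/q),\Z)\le\delta\big\}\le C_\epsilon(\delta Q^3+Q^{2+\epsilon}).
$$
\end{theo}

\begin{prop}\label{good}
For each fixed $K$, all but $o(\Lambda^2)$ points of $\cL$ are good.
\end{prop}

\begin{proof}
{\it Step 1: The number of partners.} Let $x_2=\Xi(x_1)$ be the level curve $H=1$, and put $F(\mu,t)=\mu\,\Xi(t/\mu)$. Then $H(t,F(\mu,t))=\mu$. Define
$$
f(t_1,t_2)=F(H(1,t_1),t_2)
$$
near $t^0=\big(A(\omega_*)/(2\pi I(\omega_*)),\,1\big)$. Since $F$ is homogeneous of degree one, its Hessian is singular, and therefore
$$
\det\nabla^2f=\pa_\mu F\cdot\pa_t^2F\cdot\pa_2^2H(1,t_1).
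$$
Here $\pa_\mu F=1/\pa_2H$ and $\pa_t^2F=\Xi''/\mu$ are nonzero, and the last factor is nonzero by \eqref{hess}.

If $\alpha,\alpha'$ are partners, then $4\alpha=(q,a_1)$ and $4\alpha'=(a_2,b)$ are integer points with $1\le q\le C\Lambda$. They satisfy $H(a_2,b)=qH(1,a_1/q)+O(\Lambda^{-1})$, and so $b=qf(a/q)+O(\Lambda^{-1})$. Since $J$ is small, $a/q$ lies in the neighbourhood $U$ of Theorem~\ref{Huang}. Hence there are $O(\Lambda^{2.001})$ pairs of partners, and only $O(\Lambda^{1.999})$ points have more than $\Lambda^{0.002}$ partners.

\medskip
{\it Step 2: Nearby partners.} Fix $d\in\Z^2$ with $0<|d|\le\Lambda^{0.51}$, and let $\cL_d$ be the set of $\alpha$ for which $\alpha+d$ is a partner. For $\alpha\in\cL_d$, Taylor's formula at the midpoint gives
\begin{equation}\label{mid}
d\cdot\nabla H(\alpha+d/2)=O(\Lambda^{-1}+|d|^3\Lambda^{-2}).
\end{equation}
By \eqref{hess}, the direction of $\nabla H(x)$ is a function of the direction of $x$ with nonzero derivative. So \eqref{mid} confines the direction of $\alpha+d/2$ to an interval of length $O(\Lambda^{-1}+|d|^2\Lambda^{-2})$. Thus $\cL_d$ lies in a strip of length $O(\Lambda)$ and width $O(1+|d|^2/\Lambda)$. The sets $\cL_d$ with $|d|\le\Lambda^{0.4}$ therefore contain $O(\Lambda^{1.8})$ points in all.

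Now let $|d|>\Lambda^{0.4}$, and put $Q=\Lambda^{0.05}$. Suppose that $\alpha$ and $\alpha+m$ both belong to $\cL_d$, with $0<|m|\le Q$. Then
$$
H(\alpha+m+d)-H(\alpha+m)-H(\alpha+d)+H(\alpha)=O(\Lambda^{-1}),
$$
while the left side equals $\nabla^2H(\alpha)(d,m)+O(|d|^2Q\Lambda^{-2})$. By \eqref{mid}, $d$ is nearly orthogonal to $\nabla H(\alpha)$, whereas $\alpha\cdot\nabla H(\alpha)=H(\alpha)\ge c|\alpha|$. It follows that $|d\cdot\alpha^\perp|\ge c|d|\Lambda$. Now \eqref{hess} gives
$$
|m\cdot\alpha^\perp|\le C\big(\Lambda/|d|+|d|Q\big)\le C\Lambda^{0.6}.
$$
The number of $\alpha\in\cL$ which satisfy this inequality for some $m\in\Z^2$ with $0<|m|\le Q$ is $O(Q^2\Lambda^{1.6})=O(\Lambda^{1.7})$. We discard these points.

The remaining points of each $\cL_d$ are $Q$-separated, and lie in a strip of width $O(\Lambda^{0.02})$. So there are $O(\Lambda/Q)$ of them. Summing over the $O(\Lambda^{1.02})$ values of $d$ gives $O(\Lambda^{1.97})$ points.
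\end{proof}

A \emph{cluster} is a set $\cC$ of good points, any two of which are partners. It satisfies
\begin{equation}\label{cluster}
\#\cC\le2\Lambda^{0.002},\qquad |\omega_\alpha-\omega_{\alpha'}|\ge c\Lambda^{-0.49}\quad(\alpha\ne\alpha'\in\cC).
\end{equation}

Not every point of $\cL$ gives a quasimode. Since $\Theta\cap J$ has positive measure, we can choose a compact set $\Theta_0\subset\Theta$ of positive measure, in the interior of $J$, on which
\begin{equation}\label{dioph}
|e^{ik\omega}-1|\ge c\,k^{-2},\qquad k\in\Z\setminus\{0\}.
\end{equation}
We put
$$
\cA=\{\alpha\in\cL:\ \dist(\omega_\alpha,\Theta_0)\le C_1/\Lambda\}.
$$
The set $\{\lambda P(\omega):\omega\in\Theta_0,\ 1.2\Lambda\le\lambda\le1.8\Lambda\}$ has area at least $c\Lambda^2$. If $C_1$ is large enough, each of its points is within distance one of a point of $\cA$. Hence
\begin{equation}\label{many}
\#\cA\ge c\Lambda^2 .
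\end{equation}

\section{Quasimodes and their boundary values}\label{quasi}

The quasimodes are those of Keller--Rubinow and Lazutkin, to leading order only. We write them as superpositions of plane waves, so that no analysis at the caustic is needed. A function on $\T$ or $Y$, depending on $\alpha$ and $\Lambda$, is called \emph{tame} if it and each of its derivatives are bounded uniformly in these parameters.

Fix $\alpha\in\cA$, and write $\lambda=\lambda_\alpha$ and $\omega=\omega_\alpha$. We suppress $\omega$ from the notation, and identify $Y$ with $\T$ by $s=S(\phi)$. The definition of $\cL$ says that $\lambda I\in\Z$, so that $e^{i\lambda\sigma}$ is single valued, and that
\begin{equation}\label{sign}
\varepsilon:=e^{i(\lambda A-\pi/2)}=\begin{cases}-1&\text{(Dirichlet)},\\ +1&\text{(Neumann, Robin)}.\end{cases}
\end{equation}
Let $t(x,\phi)=(x-y(S(\phi)))\cdot e(\psi(\phi))$ be the distance along the chord labelled by $\phi$. For tame functions $f,g$ on $\T$, define
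$$
w[f,g](x)=e^{-i\pi/4}\Big(\frac\lambda{2\pi}\Big)^{1/2}\int_\T e^{i\lambda(\sigma(S(\phi))+t(x,\phi))}\big(f(\phi)+g(\phi)\,t(x,\phi)\big)\,\psi'(\phi)^{1/2}\,d\phi .
$$

\begin{lem}\label{waves}
We have $\|w[f,g]\|_{L^2(\Omega)}=O(1)$ and
\begin{equation}\label{helm}
(\Delta+\lambda^2)\,w[f,g]=2i\lambda\,w[g,0].
\end{equation}
Put $p=(S'\sin\theta)^{-1/2}$ and $f_1(\phi)=(f+g\ell)(\phi-\omega)$. Then on $Y$,
\begin{equation}\label{traces}
\begin{aligned}
w[f,g]&=e^{i\lambda\sigma}\big(p\,(f+\varepsilon f_1)+\lambda^{-1}r_0\big),\\
\pa_nw[f,g]&=i\lambda\,e^{i\lambda\sigma}\big(p\sin\theta\,(f-\varepsilon f_1)+\lambda^{-1}r_1\big),
\end{aligned}
\end{equation}
where $r_0$ and $r_1$ are tame.
\end{lem}

\begin{proof}
For any function $a$ on $\T$,
$$
\Big\|\lambda^{1/2}\int_\T e^{i\lambda x\cdot e(\psi)}a(\psi)\,d\psi\Big\|_{L^2(\Omega)}\le C\|a\|_{L^2(\T)} .
$$
To see this, cut $\T$ into four arcs and apply Plancherel's theorem on horizontal or vertical lines. The $L^2$ bound follows, since $t$ is affine in $x$. Equation \eqref{helm} follows by differentiating under the integral sign.

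Let $\Phi=\sigma(S(\phi))+t(x,\phi)$ be the phase. Since $\pa_s\sigma=\cos\theta=y'\cdot e(\psi)$, we have
\begin{equation}\label{dphase}
\pa_\phi\Phi=\psi'\,\big(x-y(S(\phi))\big)\cdot e^\perp(\psi)=\psi'\,\big(x-y(S_1(\phi))\big)\cdot e^\perp(\psi).
\end{equation}
So for $x=y(s)\in Y$ there are exactly two critical points, given by the chord which starts at $x$ and the chord which ends there. At the first,
$$
\Phi=\sigma(s),\qquad t=0,\qquad \pa_\phi^2\Phi=\psi'S'\sin\vartheta>0,\qquad \pa_nt=\sin\vartheta .
$$
At the second,
$$
\Phi=\sigma(S(\phi))+\ell(\phi),\qquad t=\ell(\phi),\qquad \pa_\phi^2\Phi=-\psi'S_1'\sin\vartheta_1<0,\qquad \pa_nt=-\sin\vartheta_1 .
$$

If $\omega\in\Theta$, then the second critical point is obtained from the first by subtracting $\omega$. In that case $S_1'$ and $\vartheta_1$ at the second point equal $S'$ and $\vartheta$ at the first, and the second critical value is $\sigma(s)+A$ by \eqref{string}. For $\alpha\in\cA$, these statements hold up to errors $O(\Lambda^{-\infty})$ in $C^\infty(Y)$, by \eqref{flat}. The method of stationary phase with parameters \cite[\S7.7]{Ho}, together with \eqref{sign}, now gives \eqref{traces}.
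\end{proof}

We define $v_\alpha=w[1,0]$. It solves $(\Delta+\lambda_\alpha^2)v_\alpha=0$ exactly, and by \eqref{traces} it satisfies the boundary condition to leading order. From here on we write $\sigma_\alpha=\sigma(\cdot,\omega_\alpha)$. The next lemma moves inner products with $v_\alpha$ to the small arc $\Gamma$.

\begin{lem}\label{reduce}
\begin{itemize}
\item[(i)] For $\alpha\in\cA$, we have $\|v_\alpha\|_{L^2(\Omega)}^2=2\pi\bar\ell(\omega_\alpha)+O(\Lambda^{-1})$.
\item[(ii)] There are tame functions $b_\alpha$, supported in $\Gamma$, such that if $|\lambda_j^2-\lambda_\alpha^2|\le K$, then
$$
\int_\Omega u_jv_\alpha\,dx=\int_Yu_j^b\,b_\alpha e^{i\lambda_\alpha\sigma_\alpha}\,ds+O\big(\Lambda^{-1}(1+\|u_j^b\|_{L^2(Y)})\big).
$$
\item[(iii)] If $\cC\subset\cA$ is a cluster, then $\sum_{\alpha\in\cC}\big|\int_\Omega uv_\alpha\,dx\big|^2\le C\|u\|^2$ for all $u\in L^2(\Omega)$.
\end{itemize}
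\end{lem}

\begin{proof}
Fix a nonzero smooth function $\chi\ge0$ supported in the interior of $\Gamma$. Let $\chi_\alpha$ be the multiple of $\chi$ whose mean with respect to $\phi$ is $\bar\ell(\omega)$. Choose $\omega^*\in\Theta_0$ with $|\omega-\omega^*|\le C_1/\Lambda$. By \eqref{dioph}, the equation
$$
f(\phi)-f(\phi-\omega^*)=\ell(\phi-\omega)-\chi_\alpha(\phi),
$$
whose right side has mean zero, can be solved by Fourier series with $f$ tame. Put $V=(2i\lambda)^{-1}w[f,1]$. Then
$$
(\Delta+\lambda^2)V=v_\alpha,\qquad \|V\|_{L^2(\Omega)}=O(\Lambda^{-1}).
$$
Moreover $f-f_1=-\chi_\alpha+O(\Lambda^{-1})$ in \eqref{traces}. Thus on $Y$,
\begin{equation}\label{Vtraces}
\begin{aligned}
&V=\tfrac i{2\lambda}\,p\,\chi_\alpha e^{i\lambda\sigma}+O(\Lambda^{-2}),&&\pa_nV=O(1)&&\text{(Dirichlet)},\\
&\pa_nV=-\tfrac12\,p\sin\theta\,\chi_\alpha e^{i\lambda\sigma}+O(\Lambda^{-1}),&&V=O(\Lambda^{-1})&&\text{(Robin)}.
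\end{aligned}
\end{equation}
If $U$ is smooth on $\overline\Omega$ and $(\Delta+\mu^2)U=0$, then Green's formula gives
\begin{equation}\label{green}
\int_\Omega Uv_\alpha\,dx=(\lambda^2-\mu^2)\int_\Omega UV\,dx+\int_Y\big(V\pa_nU-U\pa_nV\big)\,ds .
\end{equation}
Taking $U=u_j$ proves (ii), with $b_\alpha=\frac i2p\chi_\alpha$ in the Dirichlet case and $b_\alpha=\frac12p\sin\theta\,\chi_\alpha$ in the Robin case.

Next take $U=\overline{v_{\alpha'}}$, where $\alpha'\in\cA$ is either $\alpha$ or a partner of $\alpha$. From \eqref{traces}, \eqref{Vtraces} and \eqref{green},
\begin{equation}\label{gram}
\int_\Omega v_\alpha\overline{v_{\alpha'}}\,dx=\int_Ye^{i(\lambda_\alpha\sigma_\alpha-\lambda_{\alpha'}\sigma_{\alpha'})}\,p_\alpha\,p_{\alpha'}\sin\theta\;\chi_\alpha\,ds+O(\Lambda^{-1}).
\end{equation}
Here $\theta$ stands for $\theta(s,\omega_{\alpha'})$ in the Dirichlet case and for $\theta(s,\omega_\alpha)$ in the Robin case. When $\alpha'=\alpha$, the integral is $\int\chi_\alpha\,d\phi=2\pi\bar\ell$. This proves (i).

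Suppose that $\alpha\ne\alpha'$ lie in a cluster. Since $\pa_\omega\eta\ne0$, the first derivative of the phase in \eqref{gram} is comparable to $\Lambda|\omega_\alpha-\omega_{\alpha'}|$, and the second derivative is at most of this size. By \eqref{cluster} and one integration by parts, \eqref{gram} is $O(\Lambda^{-1/2})$. As $\#\cC\le2\Lambda^{0.002}$, the Gram matrix of $\{v_\alpha\}_{\alpha\in\cC}$ has bounded norm, which is (iii).
\end{proof}

\begin{lem}\label{width}
There are constants $K$ and $c>0$ such that, for all large $\Lambda$ and all $\alpha\in\cA$,
$$
\sum_{j:\ |\lambda_j^2-\lambda_\alpha^2|\le K}\Big|\int_\Omega u_jv_\alpha\,dx\Big|^2\ge c .
$$
\end{lem}

\begin{proof}
We correct $v_\alpha$ so that it satisfies the boundary condition exactly. Let $\tilde B=B$ in the Dirichlet case and $\tilde B=(i\lambda\sin\theta)^{-1}B$ in the Robin case. In both cases \eqref{traces} gives
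$$
\tilde Bw[f,g]=e^{i\lambda\sigma}\big(p\,(f-f_1)+\lambda^{-1}r\big)
$$
with $r$ tame. In particular $\tilde Bv_\alpha=\lambda^{-1}e^{i\lambda\sigma}r_2$ with $r_2$ tame. Take $f=r_2/p$ and $g=-f/\ell$, so that $f_1=0$, and put $z_1=\lambda^{-1}w[f,g]$. By Lemma~\ref{waves},
$$
\|z_1\|=O(\Lambda^{-1}),\qquad \|(\Delta+\lambda^2)z_1\|=O(1),\qquad \tilde B(v_\alpha-z_1)=\lambda^{-2}e^{i\lambda\sigma}r_3
$$
with $r_3$ tame.

We remove the last term by a boundary layer. Let $\rho$ be the distance to $Y$, and use $(s,\rho)$ as coordinates near $Y$. In the Dirichlet case put $z_2=\lambda^{-2}e^{i\lambda\sigma}r_3\,\zeta(\lambda\rho)$, where $\zeta\in C_c^\infty([0,\infty))$ and $\zeta(0)=1$. In the Robin case multiply this by $i\sin\theta$, and take $\zeta(0)=0$, $\zeta'(0)=1$. Then $\tilde Bz_2=\lambda^{-2}e^{i\lambda\sigma}r_3$, and $\|z_2\|+\|(\Delta+\lambda^2)z_2\|=O(\Lambda^{-1/2})$.

The function $\tilde v=v_\alpha-z_1-z_2$ is thus in the domain of the Laplacian, with $\|\tilde v-v_\alpha\|=o(1)$ and $\|(\Delta+\lambda^2)\tilde v\|\le C_0$. By the spectral theorem, its component outside the window $|\lambda_j^2-\lambda^2|\le K$ has norm at most $C_0/K$. By Lemma~\ref{reduce}(i), whose proof does not involve $K$, the norm of $v_\alpha$ is bounded below. The lemma follows on taking $K$ large.
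\end{proof}

We now fix this value of $K$.

\section{An $L^4$ estimate on the boundary}\label{Lfour}

\begin{prop}\label{Zyg}
Let $\cC$ be a cluster, let $a_\alpha$ be tame functions supported in $\Gamma$, and suppose that $\sum_{\alpha\in\cC}|z_\alpha|^2=1$. Then
$$
\Big\|\sum_{\alpha\in\cC}z_\alpha a_\alpha e^{i\lambda_\alpha\sigma_\alpha}\Big\|_{L^4(Y)}=O(1).
$$
\end{prop}

\begin{proof}
The numbers $\lambda_\alpha$ differ by $O(\Lambda^{-1})$. We may therefore replace them all by one of them, $\lambda$, and absorb the difference into the $a_\alpha$. Expanding the fourth power, we obtain a sum over quadruples $(\alpha_1,\dots,\alpha_4)$ of terms
\begin{equation}\label{quad}
z_{\alpha_1}z_{\alpha_2}\overline{z_{\alpha_3}z_{\alpha_4}}\int_\Gamma a\,e^{i\lambda\Psi}\,ds,\qquad \Psi=\sigma_{\alpha_1}+\sigma_{\alpha_2}-\sigma_{\alpha_3}-\sigma_{\alpha_4},
\end{equation}
with $a$ tame. The quadruples for which $(\alpha_3,\alpha_4)$ is a permutation of $(\alpha_1,\alpha_2)$ contribute $O(1)$.

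Consider any other quadruple. Write $\omega_i=\omega_{\alpha_i}$ and
$$
D=|\omega_1+\omega_2-\omega_3-\omega_4|+|\omega_1-\omega_3||\omega_1-\omega_4| .
$$
If $\alpha_1\notin\{\alpha_3,\alpha_4\}$, then the second term is at least $c\Lambda^{-0.98}$ by \eqref{cluster}. Otherwise the first term is at least $c\Lambda^{-0.49}$. In either case,
\begin{equation}\label{Dlarge}
\lambda D\ge c\Lambda^{0.02}.
\end{equation}

We claim that on $\Gamma$,
\begin{equation}\label{phase}
|\Psi'|+|\Psi''|\ge cD,\qquad |\Psi'|+|\Psi''|+|\Psi'''|\le CD .
\end{equation}
For a real $C^2$ function $F$ on an interval which contains $t_1,\dots,t_4$ and $t_3+t_4-t_1$, there are points $\xi,\xi'$ in the interval with
\begin{multline}\label{mvt}
F(t_1)+F(t_2)-F(t_3)-F(t_4)\\=F'(\xi)(t_1+t_2-t_3-t_4)+F''(\xi')(t_1-t_3)(t_1-t_4).
\end{multline}
(Add and subtract $F(t_3+t_4-t_1)$.) In the applications below the interval corresponds to $J'$, and the condition on $t_3+t_4-t_1$ holds because $J$ is small.

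Applying \eqref{mvt} to $\pa_s^k\eta(s,\cdot)$ with $t_i=\omega_i$ gives the upper bound in \eqref{phase}. For the lower bound, fix $s\in\Gamma$ and use $t=\eta(s,\omega)$ as a coordinate on $J'$. Then $\Psi'=t_1+t_2-t_3-t_4$. Also $\Psi''$ is the left side of \eqref{mvt} for the function $F$ defined by $F(\eta)=\pa_s\eta$. We have $F''=\cW/(\pa_\omega\eta)^3$, which is bounded away from zero. Hence
$$
|t_1+t_2-t_3-t_4|+|t_1-t_3||t_1-t_4|\le C(|\Psi'|+|\Psi''|).
$$
The left side dominates $cD$, by \eqref{mvt} applied to $\omega$ as a function of $t$. This proves \eqref{phase}.

By \eqref{phase}, we can divide $\Gamma$ into a bounded number of arcs on each of which either $|\Psi'|\ge c'D$ or $|\Psi''|\ge c'D$. Integration by parts, or van der Corput's lemma, shows that the integral in \eqref{quad} is $O((\lambda D)^{-1/2})$. By \eqref{Dlarge} this is $O(\Lambda^{-0.01})$. Since $(\sum|z_\alpha|)^4\le(\#\cC)^2\le4\Lambda^{0.004}$, these quadruples contribute $o(1)$ in all.
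\end{proof}

\section{Proof of the main theorem --- noncircular domains}\label{Proof}

We first prove the two results stated in the introduction. Throughout this section, $j$ ranges over the indices with $\Lambda/2\le\lambda_j\le3\Lambda$. There are $O(\Lambda^2)$ of them.

\begin{proof}[Proof of Proposition~\ref{test}]
Let $\cC_j$ be the set of good points $\alpha\in\cA$ with $|\lambda_\alpha^2-\lambda_j^2|\le K$. Any two of them are partners, so $\cC_j$ is a cluster. Put
$$
c_{j\alpha}=\int_\Omega u_jv_\alpha\,dx,\qquad m_j=\sum_{\alpha\in\cC_j}|c_{j\alpha}|^2 .
$$
By \eqref{many} and Proposition~\ref{good}, $\cA$ contains at least $c\Lambda^2$ good points. So Lemma~\ref{width} gives $\sum_jm_j\ge c\Lambda^2$. On the other hand, $m_j\le C$ by Lemma~\ref{reduce}(iii). Hence there is $c_1>0$ such that $m_j\ge c_1$ for at least $c_1\Lambda^2$ indices.

The local Weyl law for boundary values \cite[Lemma 1.2]{HZ}, applied to the identity operator, does not require ergodicity. It states that $N(\lambda)^{-1}\sum_{\lambda_j\le\lambda}\|u_j^b\|_{L^2(Y)}^2$ has a finite limit. By Chebyshev's inequality, at least half of our $c_1\Lambda^2$ indices satisfy $\|u_j^b\|_{L^2(Y)}\le C$, for a suitable $C$. For these we define
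$$
G_j=m_j^{-1/2}\sum_{\alpha\in\cC_j}\overline{c_{j\alpha}}\;b_\alpha e^{i\lambda_\alpha\sigma_\alpha}.
$$
By Lemma~\ref{reduce}(ii) and \eqref{cluster},
$$
\int_Yu_j^bG_j\,ds=m_j^{1/2}+O\big(\Lambda^{-1}(\#\cC_j)^{1/2}\big)=m_j^{1/2}+o(1).
$$
Both $G_j$ and $\Lambda^{-1}G_j'$ have the form treated in Proposition~\ref{Zyg}, which gives the $L^4$ bounds. The last assertion follows from the freedom to choose $s_*$ in Lemma~\ref{bend}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{periods}]
By duality, it is enough to show that
$$
\Big\|\sum_ja_ju_j^b\Big\|_{L^2(Y)}^2\le C\Lambda\qquad\text{whenever }\sum_j|a_j|^2=1 .
$$
We use the trace inequality $\|U\|_{L^2(Y)}^2\le C\|U\|_{L^2(\Omega)}\|U\|_{H^1(\Omega)}$. In the Robin case we apply it to $U=\sum a_ju_j$, which has $H^1$ norm $O(\Lambda)$. In the Dirichlet case we apply it to the gradient of $\sum a_j\lambda_j^{-1}u_j$. This function has $H^1$ norm $O(1)$ and, by elliptic regularity, $H^2$ norm $O(\Lambda)$.
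\end{proof}

The rest of the proof of Theorem~\ref{main} has two steps.

\medskip
{\it Step 1: Sign changes.} Let $R\ge1$ be a constant to be chosen. Divide $\Gamma$ into arcs $\Gamma_k$ of equal length between $R/\Lambda$ and $2R/\Lambda$, and put
$$
D_j=\sum_k|\Gamma_k|^{-1}\Big|\int_{\Gamma_k}u_j^b\,ds\Big|^2 .
$$
Lemma~\ref{periods} gives $\sum_jD_j\le C\Lambda^2/R$. So at least half of the indices in Proposition~\ref{test} satisfy $D_j\le C/R$. Here and below, the constants are independent of $R$.

Fix such an index, and write $G=G_j$. On each arc,
$$
|\Gamma_k|\sup_{\Gamma_k}|G|^4\le\int_{\Gamma_k}|G|^4\,ds+4|\Gamma_k|\int_{\Gamma_k}|G|^3|G'|\,ds .
$$
By \eqref{test-eqn} and H\"older's inequality, the sum of these quantities is at most $CR$. Therefore
\begin{equation}\label{sups}
\sum_k|\Gamma_k|\sup_{\Gamma_k}|G|^2\le CR^{1/2}.
\end{equation}

Call an arc $\Gamma_k$ \emph{mixed} if $u_j^b$ takes both signs in its interior, and let $M$ be the number of mixed arcs. On any other arc, $\int|u_j^b|=|\int u_j^b|$. By the Cauchy--Schwarz inequality and \eqref{sups}, these other arcs contribute at most
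$$
\sum_k\sup_{\Gamma_k}|G|\;\Big|\int_{\Gamma_k}u_j^b\,ds\Big|\le CR^{1/4}D_j^{1/2}\le CR^{-1/4}
$$
to $|\int u_j^bG\,ds|$. The mixed arcs contribute at most $\|u_j^b\|_{L^2}\|G\|_{L^4}(2RM/\Lambda)^{1/4}$. Thus \eqref{test-eqn} gives
$$
c\le CR^{-1/4}+C(RM/\Lambda)^{1/4}.
$$
We fix $R$ so that the first term on the right is at most $c/2$, and conclude that $M\ge c'\Lambda$. Choosing one point from each mixed arc, with alternating signs, we find that $Z_\Gamma(u_j^b)\ge M-1$.

So for every large $\Lambda$, at least $c\Lambda^2$ indices with $\lambda_j\le3\Lambda$ satisfy $Z_\Gamma(u_j^b)\ge c\lambda_j$. By Weyl's law, this proves \eqref{main-eqn} and its local version for analytic boundaries.

\medskip
{\it Step 2: Nodal domains.} We show that, for any eigenfunction whose boundary value changes sign,
\begin{equation}\label{top}
\nu(u_j)\ge\tfrac12Z(u_j^b)+1 .
\end{equation}
This is a form of the topological argument of \cite{GRS,JZ1}.

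Take an alternating cyclic sequence of points of $Y$. Each of them has a neighbourhood in $\Omega$ on which $u_j$ has the sign of $u_j^b$ at that point. We label the point by the nodal domain containing this neighbourhood. Adjacent points have different labels. Moreover, no two labels $a\ne b$ occur in the order $abab$, since paths in $\Omega$ joining interlaced pairs of boundary points must cross.

A cyclic word with these two properties and $k\ge2$ distinct letters has length at most $2k-2$. This is clear if $k=2$ or if no letter is repeated. Otherwise, take two occurrences of a letter which are as close together as possible. Any letter between them occurs only once in the whole word. Delete one such letter and, if its two neighbours are equal, delete one of them too. The new word has the same two properties and $k-1$ letters, and it is shorter by at most two. The claim follows by induction, and this proves \eqref{top}. \qed

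\section{The disc, and domains with holes}\label{disc}

\subsection{The disc}
Here $\cW$ vanishes identically, but the eigenfunctions are explicit. We may assume that the radius is one. By Siegel's theorem, the Bessel functions $J_m$ of different integer orders $m\ge0$ have no common positive zero \cite[\S15.28]{Wa}. The same is true of their derivatives \cite{HS}. So each Dirichlet or Neumann eigenspace involves a single order $m$, and the boundary value of a real eigenfunction is a nonzero multiple of $\cos(ms-s_0)$. It has at least $m|\Gamma|/\pi-2$ sign changes on an arc $\Gamma$.

For each $m$, the number of corresponding $\lambda_j\le\lambda$ is $O(\lambda)$, uniformly in $m$, because the radial operator increases with $m$. Thus only $O(\epsilon\lambda^2+\lambda)$ eigenfunctions with $\lambda_j\le\lambda$ have $m\le\epsilon\lambda$. For small $\epsilon$ this is less than $N(\lambda)/2$. Together with \eqref{top}, this completes the proof of Theorem~\ref{main}. \qed

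\subsection{Domains with holes}
Let $\Omega$ be obtained from a noncircular domain $\Omega_0$, as in Theorem~\ref{main}, by removing finitely many disjoint closed sets, each bounded by a smooth Jordan curve in the interior of $\Omega_0$. Then Theorem~\ref{main} holds for $\Omega$, with the sign changes counted on $\pa\Omega_0$.

To see this, we apply \S\S\ref{circles}--\ref{BS} to $\Omega_0$. We take $\omega_*$ so small that the chords with $\omega\in J'$ avoid a neighbourhood of the holes. By \eqref{dphase}, the phase $\Phi$ has no critical points for $x$ in this neighbourhood. So the functions $w[f,g]$ are $O(\Lambda^{-\infty})$ there, with all their derivatives. We multiply them by a fixed cutoff which vanishes near the holes and equals one outside this neighbourhood. The formulae of \S\ref{quasi} then change by $O(\Lambda^{-\infty})$. The remaining ingredients are Weyl's law, the local Weyl law, the trace inequality and the crossing of interlaced paths, all of which hold for $\Omega$.

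\section{Appendix. Short chords}

We prove the expansion used in Lemma~\ref{bend}.

\begin{lem}\label{chords}
Let $\theta$ and $\theta_1$ be the angles at the two ends of the chord from $s=t-\delta/2$ to $s_1=t+\delta/2$. Then
$$
\log\frac{\sin(\theta_1/2)}{\sin(\theta/2)}=\frac{\kappa'}{3\kappa}\,\delta+\Big(\frac{\kappa'''}{120\kappa}+R_1\Big)\delta^3+O(\delta^4),
$$
where $R_1$ is a polynomial in $\kappa^{\pm1},\kappa',\kappa''$, and all coefficients are evaluated at $t$.
\end{lem}

\begin{proof}
Let $\langle\cdot\rangle$ denote the mean over $[s,s_1]$. The direction of the chord is
$$
\psi=\arg\langle e^{i\tau}\rangle=\langle\tau\rangle-\tfrac16\big\langle(\tau-\langle\tau\rangle)^3\big\rangle+O(\delta^5)=\langle\tau\rangle-\tfrac1{720}\kappa^2\kappa'\delta^4+O(\delta^5).
$$
Taylor's formula gives
\begin{align*}
\tau(s)+\tau(s_1)&=2\tau(t)+\tfrac14\kappa'\delta^2+\tfrac1{192}\kappa'''\delta^4+O(\delta^6),\\
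2\langle\tau\rangle&=2\tau(t)+\tfrac1{12}\kappa'\delta^2+\tfrac1{960}\kappa'''\delta^4+O(\delta^6).
\end{align*}
Since $\theta=\psi-\tau(s)$ and $\theta_1=\tau(s_1)-\psi$, it follows that
\begin{align*}
\theta_1+\theta&=\kappa\delta+\tfrac1{24}\kappa''\delta^3+O(\delta^5),\\
\theta_1-\theta&=\tfrac16\kappa'\delta^2+\big(\tfrac1{240}\kappa'''+\tfrac1{360}\kappa^2\kappa'\big)\delta^4+O(\delta^5).
\end{align*}
Put $q=(\theta_1-\theta)/(\theta_1+\theta)$. Then
$$
\log\frac{\sin(\theta_1/2)}{\sin(\theta/2)}=2q+\tfrac23q^3-\tfrac1{24}(\theta_1^2-\theta^2)+O(\delta^4).
$$
To this order, $\kappa'''$ appears only in the term $2q$, and the lemma follows.
\end{proof}

\begin{thebibliography}{HHHZ}

\bibitem[Ar]{Ar} V. I. Arnold, \emph{Modes and quasimodes}, Funct. Anal. Appl. 6 (1972), 94--101.

\bibitem[BGS]{BGS} G. Blum, S. Gnutzmann and U. Smilansky, \emph{Nodal domains statistics: a criterion for quantum chaos}, Phys. Rev. Lett. 88 (2002), 114101.

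\bibitem[BR]{BR} J. Bourgain and Z. Rudnick, \emph{Nodal intersections and $L^p$ restriction theorems on the torus}, Israel J. Math. 207 (2015), 479--505.

\bibitem[Bu]{Bu} N. Burq, \emph{Quantum ergodicity of boundary values of eigenfunctions: a control theory approach}, Canad. Math. Bull. 48 (2005), 3--15.

\bibitem[GH]{GH} S. Gomes and A. Hassell, \emph{Semiclassical scarring on tori in KAM Hamiltonian systems}, J. Eur. Math. Soc. 24 (2022).

\bibitem[GL]{GL} P. G\'erard and \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993), 559--607.

\bibitem[GRS]{GRS} A. Ghosh, A. Reznikov and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013), 1515--1568.

\bibitem[He]{He} H. Hezari, \emph{Quantum ergodicity and $L^p$ norms of restrictions of eigenfunctions}, Comm. Math. Phys. 357 (2018); arXiv:1606.08066.

\bibitem[HHHZ]{HHHZ} X. Han, A. Hassell, H. Hezari and S. Zelditch, \emph{Completeness of boundary traces of eigenfunctions}, Proc. London Math. Soc. 111 (2015), 749--773.

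\bibitem[H\"o]{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem[HS]{HS} B. Helffer and M. Persson Sundqvist, \emph{On nodal domains in Euclidean balls}, Proc. Amer. Math. Soc. 144 (2016), 4777--4791.

\bibitem[Hu]{Hu} J.-J. Huang, \emph{The density of rational points near hypersurfaces}, Duke Math. J. 169 (2020), 2045--2077.

\bibitem[HZ]{HZ} A. Hassell and S. Zelditch, \emph{Quantum ergodicity of boundary values of eigenfunctions}, Comm. Math. Phys. 248 (2004), 119--168; arXiv:math/0211140.

\bibitem[JZ1]{JZ1} J. Jung and S. Zelditch, \emph{Number of nodal domains and singular points of eigenfunctions of negatively curved surfaces with an isometric involution}, J. Differential Geom. 102 (2016); arXiv:1310.2919.

\bibitem[JZ2]{JZ2} J. Jung and S. Zelditch, \emph{Number of nodal domains of eigenfunctions on non-positively curved surfaces with concave boundary}, Math. Ann. 364 (2016); arXiv:1401.4520.

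\bibitem[KP]{KP} V. Kovachev and G. Popov, \emph{Invariant tori for the billiard ball map}, Trans. Amer. Math. Soc. 317 (1990), 45--81.

\bibitem[KR]{KR} J. B. Keller and S. I. Rubinow, \emph{Asymptotic solution of eigenvalue problems}, Ann. Physics 9 (1960), 24--75.

\bibitem[La1]{La1} V. F. Lazutkin, \emph{The existence of caustics for a billiard problem in a convex domain}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973), 186--216.

\bibitem[La2]{La2} V. F. Lazutkin, \emph{KAM Theory and Semiclassical Approximations to Eigenfunctions}, Springer, 1993.

\bibitem[Po]{Po} G. Popov, \emph{Invariants of the length spectrum and spectral invariants of planar convex domains}, Comm. Math. Phys. 161 (1994), 335--364.

\bibitem[P\"o]{Poe} J. P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982), 653--696.

\bibitem[TZ]{TZ} J. A. Toth and S. Zelditch, \emph{Counting nodal lines which touch the boundary of an analytic domain}, J. Differential Geom. 81 (2009), 649--686.

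\bibitem[Wa]{Wa} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem[Ze]{Ze} S. Zelditch, \emph{Logarithmic lower bound on the number of nodal domains}, J. Spectr. Theory 6 (2016); arXiv:1510.05315.

\bibitem[Zy]{Zy} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974), 189--201.

\end{thebibliography}

\end{document}
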